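# Unimodular polynomials whose maximum modulus is $\sqrt n+O(1)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, for every $n$, a polynomial of degree $n$ whose coefficients all have modulus $1$ and whose maximum modulus on the unit circle is at most $\sqrt n+C$, where $C$ is an absolute constant. Erdős conjectured in 1957 that the excess over $\sqrt n$ is always at least of order $\sqrt n$. Kahane disproved this, and Bombieri and Bourgain reduced the excess to $O(n^{7/18+\varepsilon})$. Our polynomials have modulus $\sqrt n+O(1)$ outside sixteen arcs of length $O(n^{-1/4})$. It also follows that the Sidon constant of $\{0,1,\ldots,n\}$ is $\sqrt n+O(1)$. The construction is deterministic. It turns the disturbance caused by the two ends of the coefficient sequence from a change of modulus into a change of phase.

## 1. Introduction and Notation

We write $\partial D$ for the unit circle and put $e(x):=\exp(2\pi ix)$. The unimodular polynomials of degree $n$ form the class
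$$\mathcal K_n:=\Big\{\sum_{k=0}^n a_kz^k:\ a_k\in\mathbb C,\ |a_k|=1\Big\},$$
and the Littlewood polynomials form the subclass $\mathcal L_n$ in which every $a_k$ is $1$ or $-1$. For a polynomial $P$ and $0<q<\infty$ let
$$M_q(P):=\Big(\int_0^1|P(e(\theta))|^q\,d\theta\Big)^{1/q},\qquad M_\infty(P):=\max_{z\in\partial D}|P(z)|.$$
The limit $M_0(P)$ of $M_q(P)$ as $q\to0+$ is the Mahler measure. Every $P\in\mathcal K_n$ satisfies
$$M_0(P)\le M_2(P)=\sqrt{n+1}\le M_\infty(P).\tag{1.1}$$
The flatness problems of Mahler, Erdős and Littlewood ask how small the two gaps in (1.1) can be.

The Fekete polynomials $f_p$, whose coefficients are the Legendre symbols modulo a prime $p$, have long been a test case. Erdélyi [E-17] showed that $M_0(f_p)\ge c\sqrt p$ for large $p$, with a constant $c>1/2$. Klurman, Lamzouri and Munsch [K-23] then proved that $M_0(f_p)/\sqrt p$ tends to a limit, approximately $0.74$. So these polynomials stay well away from equality in (1.1). Littlewood polynomials whose modulus has order $\sqrt n$ on the whole circle were found by Balister, Bollobás, Morris, Sahasrabudhe and Tiba [B-20]. A recent preprint of OpenAI [O-26] obtains modulus $(1+o(1))\sqrt n$. Lower bounds for $M_\infty$ on $\mathcal L_n$ are discussed in [E-26].

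In $\mathcal K_n$ the means of small order are known to come very close to $\sqrt n$. The first statement below is due to Newman [N-65], the second to Beller and Newman [B-73].

**Theorem 1.1.** *There are $P_n\in\mathcal K_n$ with $M_1(P_n)\ge\sqrt n-O(1)$, and there are $Q_n\in\mathcal K_n$ with $M_0(Q_n)\ge\sqrt n-O(\log n)$.*

Much less has been known about the maximum. Erdős [E-57, Problem 22] conjectured that $M_\infty(P)\ge(1+c)\sqrt{n+1}$ for all $P\in\mathcal K_n$ and $n\ge1$, with an absolute constant $c>0$. The polynomials with quadratic phases studied by Littlewood (see [L-66]) are nearly flat outside a short arc, but on that arc they exceed $\sqrt n$ by a constant factor. Building on work of Körner [Kö-80], Kahane [K-80] disproved the conjecture.

**Theorem 1.2.** *There are $P_n\in\mathcal K_n$ such that, uniformly for $z\in\partial D$,*
$$|P_n(z)|=\sqrt n+O\big(n^{1/2-1/17}\sqrt{\log n}\big).$$

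The smallest published value of $M_\infty$ on $\mathcal K_n$ that we know of comes from the following theorem of Bombieri and Bourgain [B-09].

**Theorem 1.3.** *For every $\varepsilon>0$ there are $P_n\in\mathcal K_n$ such that, uniformly for $z\in\partial D$,*
$$|P_n(z)|=\sqrt n+O_\varepsilon\big(n^{7/18+\varepsilon}\big).$$

A relaxed form of Erdős's problem drops the condition $|a_k|=1$. It asks for the Sidon constant
$$\mu(n):=\sup\frac{|a_0|+\cdots+|a_n|}{M_\infty(P)},$$
where $P(z)=\sum a_kz^k$ runs over all nonzero complex polynomials of degree at most $n$. The Cauchy–Schwarz inequality gives $\mu(n)\le\sqrt{n+1}$, and Beller and Newman [B-71] showed that $\mu(n)\sim\sqrt n$. The next result is also from [B-09].

**Theorem 1.4.** *For every $\varepsilon>0$ we have $\mu(n)\ge\sqrt n-O_\varepsilon\big((\log n)^{3/2+\varepsilon}\big)$.*

For a finitely supported sequence $v$ on $\mathbb Z$, and for real $\theta$, we write
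$$\widehat v(\theta):=\sum_k v(k)e(-k\theta),\qquad \delta=\delta(\theta):=\operatorname{dist}\big(\theta,\tfrac1{16}\mathbb Z\big).$$

## 2. New Results

We show that the right-hand gap in (1.1) can be kept bounded.

**Theorem 2.1.** *There is an absolute constant $C$ such that for every $n\ge1$ there is a $P_n\in\mathcal K_n$ satisfying*
$$\sqrt n-C-\frac{C\sqrt n}{1+n\,\delta(\theta)^2}\ \le\ |P_n(e(\theta))|\ \le\ \sqrt n+C,\qquad \theta\in\mathbb R.$$
*In particular,*
$$\min_{P\in\mathcal K_n}\ \max_{z\in\partial D}|P(z)|=\sqrt n+O(1).$$

The excess is thus of the same order as the effect of changing a single coefficient.

**Corollary 2.2.** *The polynomials $P_n$ satisfy $|P_n(e(\theta))|=\sqrt n+O(1)$ whenever $\delta(\theta)\ge n^{-1/4}$. Moreover,*
$$\int_0^1\big||P_n(e(\theta))|-\sqrt n\big|\,d\theta=O(1),$$
*and $M_q(P_n)=\sqrt n+O(1+1/q)$ for all $0<q\le\infty$. The implied constants are absolute.*

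**Corollary 2.3.** *We have $\mu(n)=\sqrt n+O(1)$, and unimodular polynomials attain this value up to a bounded error.*

Theorem 2.1 gives no lower bound within distance $O(n^{-1/2})$ of the sixteenth roots of unity, so it does not improve the lower estimate in Theorem 1.3 there. We do not know whether the excess can tend to zero. The construction uses complex coefficients and says nothing about $\mathcal L_n$.

We outline the idea. Think of the index $k$ as time. A sequence whose frequency sweeps through an interval at the rate $1/M^2$ has a transform of modulus about $M$ on that interval. Sweeping faster near a given frequency lowers the modulus there. This makes room for errors of size $\sqrt n/(1+n\delta^2)$, and it costs only $O(1)$ in $M$, because that function has a bounded integral.

The abrupt start of the sequence is a more serious obstacle. It produces an error of size $1/\delta$, and making room for it in the same way would cost $\log n$. We remove its first-order effect on the modulus instead. If $U$ is a main term and $E$ is a small error, then
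$$U+E-\frac{U^2}{|U|^2}\,\overline E$$
has modulus $|U|+O(|E|^2/|U|)$. The third term is the transform of a weak signal that sweeps at half the speed of the main one. We arrange that, where this weak signal is needed, the main signal itself consists of two frequencies sweeping at half speed. The weak signal can then be added at a right angle to it, and the coefficients remain exactly unimodular.

Shaping a transform through the curvature of the phase is a classical device. It is used, with the two variables exchanged, in [O-26]. The description of a small phase change by two opposite echoes goes back to Wheeler [W-39]. What we add is a way to supply the second echo without leaving $\mathcal K_n$.

## 3. Lemmas

Let $B\ge1$ and $K\ge1$ be constants, to be fixed in this order in Section 5. Let $L$ be an integer that is sufficiently large in terms of $B$ and $K$. Put $N:=16L$, let $M$ be the positive solution of
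$$M^2=N+16\pi BKM,$$
and put
$$R:=KM,\qquad \rho:=M/\sqrt B.$$
Since $M(M-16\pi BK)=N$, we have
$$\sqrt N\le M\le\sqrt N+16\pi BK.\tag{3.1}$$
We may therefore assume that $1\le\rho\le M\le R\le L/10$.

**Convention.** Until $K$ is fixed, the constants implied by $O$ and $\gg$ may depend on $B$ and on the order of a derivative, but not on $K$, $L$ or $\theta$. The constants $c_1,c_2$ are absolute.

Define
$$G(t):=1+B\sum_{j\in\mathbb Z}\frac{R^2}{R^2+(t-jL)^2}.$$
This function is even and $L$-periodic, and $\int_0^LG=L+\pi BR=M^2/16$. Let $\varphi$ be given by
$$\varphi''=G/M^2,\qquad \varphi(0)=\varphi'(0)=0.$$
Then $\varphi'(t+L)=\varphi'(t)+1/16$, and hence
$$\varphi(t+jL)=\varphi(t)+\frac{jt}{16}+\varphi(jL),\qquad j\in\mathbb Z.\tag{3.2}$$
Let $h$ be the inverse function of $\varphi'$. It is odd, and $h(\theta+1/16)=h(\theta)+L$. Put
$$\Phi(\theta):=\varphi(h(\theta))-\theta h(\theta),\qquad A(\theta):=\frac{M}{\sqrt{G(h(\theta))}}.$$
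The function $A$ is even and has period $1/16$.

**Lemma 3.1.** *For every $m\ge0$ we have*
$$G^{(m)}(t)=O\big((M+\operatorname{dist}(t,L\mathbb Z))^{-m}\big).\tag{3.3}$$
*Furthermore,*
$$M^2\ge h'(\theta)\gg M^2,\qquad M^2\delta\ge\operatorname{dist}(h(\theta),L\mathbb Z)\gg M^2\delta.\tag{3.4}$$
*If $\delta\ge K/M$, then*
$$\frac{K^2}{8M\delta^2}\le M-A(\theta)=O\Big(\frac{K^2}{M\delta^2}\Big).\tag{3.5}$$

We need the method of stationary phase with an error term that depends on the local scale of smoothness.

**Lemma 3.2.** *Let $\Delta:\mathbb R\to[1,\infty)$ be $1$-Lipschitz. Let $\psi$ be a smooth real function on $\mathbb R$, and let $a$ be smooth with compact support. Suppose that*
$$\psi''\ge\tfrac12,\qquad |a^{(m)}|+|\psi^{(m+2)}|\le C_m\Delta^{-m}\quad(m\ge0).$$
*Let $s_0$ be the zero of $\psi'$. Then*
$$\int a(s)e(\psi(s))\,ds=\frac{a(s_0)}{\sqrt{\psi''(s_0)}}\,e\big(\psi(s_0)+\tfrac18\big)+O\big(\Delta(s_0)^{-2}\big).$$
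*If $a$ vanishes on $(s_0-d,s_0+d)$ for some $d\ge1/4$, then the integral is $O(d^{-2})$. In this lemma the implied constants depend only on finitely many of the $C_m$.*

The next lemma evaluates the transform of a sweep at full speed ($\kappa=1$) or at half speed ($\kappa=2$).

**Lemma 3.3.** *Let $\kappa\in\{1,2\}$. Let $a$ be a smooth function supported in an interval of length $4L$, and suppose that*
$$a^{(m)}(t)=O\big((M+\operatorname{dist}(t,\kappa L\mathbb Z))^{-m}\big),\qquad m\ge0.$$
*Put $v(k):=a(k)e(\kappa\varphi(k/\kappa))$. Then*
$$\widehat v(\theta)=\sqrt\kappa\,A(\theta)\sum_{\nu\in\mathbb Z}a\big(\kappa h(\theta+\nu)\big)\,e\big(\kappa\Phi(\theta+\nu)+\tfrac18\big)+O\Big(\frac{M}{(1+M\delta)^2}\Big).\tag{3.6}$$
*If $\delta\le K/M$, then*
$$|\widehat v(\theta)|\le c_1\rho\int|a'(t)|\,dt+O(1/M).\tag{3.7}$$

We now define the pieces of the coefficient sequence. Let
$$w(t):=\frac1{\sqrt2\,\pi}\,\frac{M(t-6L)}{M^2+(t-6L)^2},\qquad \eta(k):=\frac{e(k/4-1/8)+e(1/8-k/4)}{\sqrt2}.$$
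Then $|w|<1/8$, and $\eta$ is the periodic sequence $1,1,-1,-1,\ldots$. Hence the sequences
$$\begin{aligned}
u_0(k)&:=e(3k/16),\\
u_1(k)&:=e(\varphi(k)),\\
u_2(k)&:=e\big(2\varphi(k/2)-\tfrac18\big)\Big(w(k)+i\,\eta(k)\sqrt{1-w(k)^2}\Big)
\end{aligned}$$
are all unimodular. The term $w(k)$ is the weak signal described in Section 2.

Fix a smooth nondecreasing function $\sigma$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put
$$\chi(t):=\sigma\Big(\frac t\rho-2\Big)\,\sigma\Big(\frac{4L-t}\rho-2\Big).$$
Thus $\chi$ is supported in $[2\rho,4L-2\rho]$ and equals $1$ on $[3\rho,4L-3\rho]$. Define
$$v_0(k):=\mathbf 1_{k\ge0}\,\sigma(2-2k/\rho)\,u_0(k),\qquad v_1(k):=\chi(k)u_1(k),\qquad v_2(k):=\chi(k-4L)u_2(k).$$
These pieces lie in $[0,N/2]$. The remaining pieces are obtained by reflection:
$$u_{5-j}(k):=e(3k/4)\,u_j(N-k),\qquad v_{5-j}(k):=e(3k/4)\,v_j(N-k),\qquad j=0,1,2.\tag{3.8}$$

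To apply Lemma 3.3 to $v_2$, put
$$y_0(k):=\chi(k-4L)\,w(k)\,e(2\varphi(k/2)),\qquad y_1(k):=\chi(k-4L)\sqrt{1-w(k)^2}\;e(2\varphi(k/2)).$$
The formula for $\eta$ gives
$$\widehat v_2(\theta)=e(-\tfrac18)\,\widehat y_0(\theta)+\frac1{\sqrt2}\,\widehat y_1(\theta-\tfrac14)+\frac i{\sqrt2}\,\widehat y_1(\theta+\tfrac14).\tag{3.9}$$
For $m\ge1$, the derivative $\chi^{(m)}$ is $O(M^{-m})$ and is supported within $3M$ of $\{0,4L\}$. Also,
$$w^{(m)}(t)=O\big(M(M+|t-6L|)^{-1-m}\big),\qquad m\ge0.\tag{3.10}$$
The points $4L,6L,8L$ belong to $2L\mathbb Z$. So Lemma 3.3 applies to $v_1$ with $\kappa=1$, and to $y_0$ and $y_1$ with $\kappa=2$. In all three cases $\int|a'|$ is bounded by an absolute constant.

The six pieces can be joined into a unimodular sequence at little cost.

**Lemma 3.4.** *There is a sequence $x$, with $|x(k)|=1$ for $0\le k\le N$ and $x(k)=0$ otherwise, such that $r:=x-(v_0+\cdots+v_5)$ satisfies*
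$$|\widehat r(\theta)|\le35\rho,\qquad \widehat r(\theta)=O\Big(\frac1{M\delta^2}\Big).$$

The last lemma contains the main cancellation. Its error has no term of size $1/\delta$. The error is also linear in $K$, whereas the gain in (3.5) is quadratic in $K$.

**Lemma 3.5.** *Let*
$$Y:=\widehat v_0+\widehat v_1+\widehat v_2,\qquad S:=\Big(\big(-\tfrac18,\tfrac14\big)\cup\big(\tfrac38,\tfrac12\big)\Big)+\mathbb Z.$$
*If $K$ is sufficiently large in terms of $B$, then for $\delta\ge K/M$ we have*
$$|Y(\theta)|=A(\theta)\,\mathbf 1_S(\theta)+O\Big(1+\frac K{M\delta^2}\Big).$$

## 4. Proofs of the Lemmas

**Proof of Lemma 3.1.** Put $d:=\operatorname{dist}(t,L\mathbb Z)$. The $m$-th derivative of $R^2/(R^2+t^2)$ is $O(R^2(R+|t|)^{-2-m})$. In the series for $(G-1)^{(m)}$, the terms other than a nearest one contribute $O(R^2L^{-2-m})$ in total. Since $R+d\le L$, we obtain
$$(G-1)^{(m)}(t)=O\big(R^2(R+d)^{-2-m}\big).\tag{4.1}$$
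This implies (3.3), because $R\ge M$. In particular, $1\le G=O(1)$. Now $h'=M^2/(G\circ h)$, and $h$ maps $\frac1{16}\mathbb Z$ onto $L\mathbb Z$. This gives (3.4).

Suppose that $\delta\ge K/M$, and take $t=h(\theta)$. Both $R$ and $d$ are at most $M^2\delta$, so
$$G(t)-1\ge\frac{R^2}{R^2+d^2}\ge\frac{K^2}{2M^2\delta^2}.$$
The last quantity is at most $1/2$, and $1-(1+y)^{-1/2}\ge y/4$ for $0\le y\le1/2$. This proves the lower bound in (3.5). For the upper bound, (4.1) and (3.4) give
$$M-A(\theta)\le M(G(t)-1)=O\Big(\frac{MR^2}{d^2}\Big)=O\Big(\frac{K^2}{M\delta^2}\Big).\qquad\square$$

**Proof of Lemma 3.2.** We begin with the second assertion. We have $|\psi'(s)|\ge|s-s_0|/2$. Hence, for $|s-s_0|\ge1/4$, the function $1/\psi'$ and its first three derivatives are $O(|s-s_0|^{-1})$. Three integrations by parts leave an integrand that is $O(|s-s_0|^{-3})$ and vanishes for $|s-s_0|<d$. Its integral is $O(d^{-2})$. The only bounds on $a$ used here are that $a$ and its first three derivatives are $O(1)$.

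For the first assertion put $d:=\Delta(s_0)$. Fix a smooth function $\beta$ that is supported in $(-1/2,1/2)$ and equals $1$ on $[-1/4,1/4]$. By the preceding paragraph, the amplitude $a(s)\big(1-\beta((s-s_0)/d)\big)$ contributes $O(d^{-2})$. The rest of the integral equals
$$d\,e(\psi(s_0))\int\beta(y)\,a(s_0+dy)\,e\big(d^2f(y)\big)\,\mathrm dy,\qquad f(y):=\frac{\psi(s_0+dy)-\psi(s_0)}{d^2}.$$
For $|y|\le1/2$ we have $\Delta(s_0+dy)\ge d/2$. So on this interval each derivative of the amplitude and of $f$ is bounded independently of $d$. Moreover $f(0)=f'(0)=0$ and $f''\ge1/2$. The stationary phase expansion [H-90, Theorem 7.7.5], with parameter $d^2\ge1$, shows that the last integral is
$$\frac{a(s_0)\,e(1/8)}{d\sqrt{\psi''(s_0)}}+O(d^{-3}).\qquad\square$$

**Proof of Lemma 3.3.** By the Poisson summation formula,
$$\widehat v(\theta)=\sum_{\nu\in\mathbb Z}J(\theta+\nu),\qquad J(\xi):=\int a(t)\,e\big(\kappa\varphi(t/\kappa)-\xi t\big)\,dt.$$
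We substitute $t=Ms$ and apply Lemma 3.2 with
$$\psi(s):=\kappa\varphi(Ms/\kappa)-\xi Ms,\qquad \Delta(s):=1+\frac{\operatorname{dist}(Ms,\kappa L\mathbb Z)}M.$$
Here $\psi''(s)=G(Ms/\kappa)/\kappa\ge1/2$. The derivative bounds follow from (3.3) and the hypothesis on $a$. The stationary point is $s_0=\kappa h(\xi)/M$, and
$$\psi(s_0)=\kappa\Phi(\xi),\qquad \frac M{\sqrt{\psi''(s_0)}}=\sqrt\kappa\,A(\xi),\qquad \Delta(s_0)\gg1+M\delta(\xi),$$
the last relation by (3.4). Thus $J(\theta+\nu)$ equals the $\nu$-th main term in (3.6), up to an error $O(M(1+M\delta)^{-2})$.

Let $I$ be an interval of length $4L$ containing the support of $a$. Then $\Omega:=\varphi'(I/\kappa)$ is an interval of length $1/(4\kappa)$. So $\operatorname{dist}(\theta+\nu,\Omega)\ge1/4$ for all $\nu$, with at most one exception. For each nonexceptional $\nu$ the main term vanishes, and (3.4) together with the second assertion of Lemma 3.2 gives
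$$J(\theta+\nu)=O\big(M^{-1}\operatorname{dist}(\theta+\nu,\Omega)^{-2}\big).$$
These terms add up to $O(1/M)$, which is $O(M(1+M\delta)^{-2})$. This proves (3.6).

For (3.7) it remains to estimate $J(\xi)$ when $|\xi-j/16|\le K/M=R/M^2$ for some integer $j$. Consider the phase $\kappa\varphi(t/\kappa)-\xi t$. On the interval $|t/\kappa-jL|\le R$ we have $G(t/\kappa)\ge1+B/2$, so the second derivative of the phase is at least
$$\frac B{4M^2}=\frac1{4\rho^2}.$$
On each of the two complementary half-lines the first derivative is monotone, and its absolute value is at least
$$\Big(1+\frac B2\Big)\frac R{M^2}-\frac R{M^2}=\frac{BK}{2M}\ge\frac1{2\rho}.$$
By van der Corput's lemma [S-93, Chapter VIII, §1.2], the integral of $e(\kappa\varphi(t/\kappa)-\xi t)$ over any interval has modulus at most $c_1\rho$, with $c_1$ absolute. An integration by parts gives $|J(\xi)|\le c_1\rho\int|a'|$. $\square$

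**Proof of Lemma 3.4.** Put
$$I_0:=[0,\rho],\qquad I_j:=[4(j-1)L+2\rho,\ 4jL-2\rho]\quad(1\le j\le4),\qquad I_5:=[N-\rho,N].$$
The sequence $v_j$ is supported in $I_j$. We set $x:=u_j$ on $I_j$. It remains to define $x$ on the five gaps between these intervals. The gap between $I_j$ and $I_{j+1}$ is an interval $(p,q)$ of length $\rho$ or $4\rho$, and it lies in
$$W_j:=[4jL-4\rho,\ 4jL+4\rho].$$

Fix $j\in\{0,\ldots,4\}$ and a residue class modulo $16$. We claim that there are smooth real functions $f_-,f_+$ on $W_j$ such that
$$f_\pm^{(m)}=O(M^{-m}),\qquad m=0,1,2,\tag{4.2}$$
and such that $u_j(k)=e(f_-(k))$ and $u_{j+1}(k)=e(f_+(k))$ for all $k\in W_j$ in the class.

To see this, write $k=4jL+s$, where $|s|\le4M$.

- The sequence $u_0$ is constant on the class.
- By (3.2), the differences $\varphi(k)-\varphi(s)$ and $2\varphi(k/2)-2\varphi(s/2)$ are constant modulo $1$ on the class. We choose these constants in $[0,1)$. The functions $\varphi(s)$ and $2\varphi(s/2)$ satisfy (4.2), since $\varphi(0)=\varphi'(0)=0$ and $\varphi''=O(M^{-2})$.
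- The last factor of $u_2(k)$ equals $\exp(i\eta(k)\arccos w(k))$. Here $\eta$ is constant on the class, and $\arccos w$ satisfies (4.2) by (3.10) and $|w|<1/8$.

This proves the claim for $u_0,u_1,u_2$. The map $k\mapsto N-k$ permutes the intervals $W_j$ and the residue classes, and $e(3k/4)$ is constant on each class. So the claim holds for $u_3,u_4,u_5$ as well.

Define on $W_j$
$$f(t):=f_-(t)+\sigma\Big(\frac{t-p}{q-p}\Big)\big(f_+(t)-f_-(t)\big),$$
and set $x(k):=e(f(k))$ for those $k$ in the gap that belong to the class. Since $\rho\gg M$, the function $f$ also satisfies (4.2). Doing this for all $j$ and all classes completes the definition of $x$.

On $I_j$, the number $v_j(k)$ is $x(k)$ times a factor in $[0,1]$. Hence $|r|\le1$. Moreover, $r$ is supported within $3\rho$ of the five points $4jL$. Therefore
$$|\widehat r(\theta)|\le5(6\rho+1)\le35\rho.$$

Next, $r(k)=0$ for $k\le\rho/2$ and for $k\ge N-\rho/2$, so the jumps of $x$ at the two ends do not appear in $r$. It follows from (4.2) and the definition of the cutoffs that, on each residue class, $r$ is the restriction of a smooth compactly supported function whose second derivative is $O(M^{-2})$. Thus $r(k)-2r(k-16)+r(k-32)$ is $O(M^{-2})$, and it is nonzero for only $O(M)$ values of $k$. Taking transforms, we get
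$$(1-e(-16\theta))^2\,\widehat r(\theta)=O(1/M).$$
Since $|1-e(-16\theta)|\ge64\delta$, the second estimate follows. $\square$

**Proof of Lemma 3.5.** We may assume that $-1/8<\theta<7/8$. Put
$$\mathcal E:=1+\frac K{M\delta^2},\qquad \gamma:=\theta-\frac3{16}.$$

We first evaluate $\widehat v_0$. Let $z:=e(-\gamma)$ and $b(t):=\sigma(2-2t/\rho)$. Since $b(k)=1$ for $k\le0$, we have
$$(1-z)\,\widehat v_0(\theta)=1+\sum_{k\in\mathbb Z}\big(b(k)-b(k-1)\big)z^k.$$
The absolute values of the second differences of $b$ have sum $O(1/M)$. A further summation by parts therefore shows that the last sum is $O(M^{-1}|1-z|^{-1})$. As $|1-z|\ge4\delta$, we obtain
$$\widehat v_0(\theta)=\frac1{1-e(-\gamma)}+O(\mathcal E).\tag{4.3}$$

Next we apply (3.6) to $\widehat v_1$ and to the three terms of (3.9). The error in each case is $O(\mathcal E)$. Since $h(j/16)=jL$, the main term of $\widehat v_1$ vanishes unless $\theta\in(0,1/4)$. The main terms of the three summands in (3.9) vanish unless $\theta$ lies in $(1/8,1/4)$, $(3/8,1/2)$ and $(-1/8,0)$, respectively.

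By (3.4) we have $\operatorname{dist}(h(\theta),L\mathbb Z)\gg KM$. If $K$ is large enough in terms of $B$, this distance exceeds $3\rho$. So on each of these four intervals the cutoff $\chi$ equals $1$ in the corresponding main term.

*Case 1: $\theta\notin(1/8,1/4)$.* Here (4.3) gives $\widehat v_0(\theta)=O(\mathcal E)$. If $\theta\notin S$, no main term is present, and $Y(\theta)=O(\mathcal E)$.

If $\theta\in S$, exactly one main term is present. For $\theta\in(0,1/8)$ its modulus is $A(\theta)$. For $\theta\in(-1/8,0)\cup(3/8,1/2)$ its modulus is
$$A(\theta)\sqrt{1-w\big(2h(\theta\pm\tfrac14)\big)^2},$$
with the appropriate sign. By (3.10) and (3.4), this value of $w$ is $O(1/(M\delta))$. So in either situation $|Y(\theta)|=A(\theta)+O(\mathcal E)$.

*Case 2: $\theta\in(1/8,1/4)$.* Now $\delta\le|\gamma|<1/16$. Writing $A=A(\theta)$ and $\Phi=\Phi(\theta)$, we have
$$Y(\theta)=\frac1{2\pi i\gamma}+A\,e\big(\Phi+\tfrac18\big)+\sqrt2\,A\,w(2h(\theta))\,e(2\Phi)+O(\mathcal E).\tag{4.4}$$
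Put $s:=h(\theta)-3L=h(\gamma)$. Then $|s|<L$, and $|s|\gg M^2\delta$ by (3.4). Also
$$M^2\gamma-s=\int_0^s(G(t)-1)\,dt=O(R).$$
The definition of $w$ gives
$$\sqrt2\,A\,w(2h(\theta))=\frac1{2\pi\gamma}\cdot\frac AM\cdot\frac{M^2\gamma}{s}\cdot\frac{4s^2}{M^2+4s^2}.$$
By (3.5), the estimates for $s$, and the inequality $K/(M\delta)\le1$, each of the last three factors is $1+O(K/(M\delta))$. Hence
$$\sqrt2\,A\,w(2h(\theta))=\frac1{2\pi\gamma}+O(\mathcal E).$$
We insert this into (4.4) and use the identity
$$e(2\Phi)-i=2i\,e\big(\Phi+\tfrac18\big)\sin\big(2\pi\Phi-\tfrac\pi4\big).$$
The result is
$$Y(\theta)=e\big(\Phi+\tfrac18\big)\Big(A+i\,\frac{\sin(2\pi\Phi-\pi/4)}{\pi\gamma}\Big)+O(\mathcal E).$$
In the large parentheses the first term is real and the second is purely imaginary. Since $A\gg M$, their sum has modulus $A+O(1/(M\gamma^2))$. Therefore $|Y(\theta)|=A+O(\mathcal E)$. $\square$

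## 5. Proofs of Theorem 2.1 and the Corollaries

**Proof of Theorem 2.1.** Let $x$ be the sequence of Lemma 3.4. By (3.8),
$$\widehat x(\theta)=Y(\theta)+e\big(N(\tfrac34-\theta)\big)\,Y(\tfrac34-\theta)+\widehat r(\theta).\tag{5.1}$$
Both $\delta(\theta)$ and $A(\theta)$ are unchanged by the reflection $\theta\mapsto3/4-\theta$.

Suppose first that $\delta\le K/M$. Trivially $|\widehat v_0|\le2\rho$. We apply (3.7) to $v_1,y_0,y_1$, and use (3.9) and the first estimate of Lemma 3.4. This gives
$$|\widehat x(\theta)|\le c_2\rho+O(1/M)=\frac{c_2M}{\sqrt B}+O(1/M),$$
where $c_2\ge1$ is absolute. We now fix $B:=4c_2^2$. Then, for large $L$,
$$|\widehat x(\theta)|\le M,\qquad \delta\le K/M.\tag{5.2}$$

Suppose next that $\delta\ge K/M$. The reflection maps $(-1/8,1/4)$ onto $(1/2,7/8)$, and it maps $(3/8,1/2)$ onto $(1/4,3/8)$. Hence exactly one of $\theta$ and $3/4-\theta$ belongs to $S$. By (5.1) and Lemmas 3.4 and 3.5, for all sufficiently large $K$ we have
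$$\big||\widehat x(\theta)|-A(\theta)\big|\le C_*\Big(1+\frac K{M\delta^2}\Big),\tag{5.3}$$
where $C_*$ depends only on $B$, which is already fixed. We now fix $K\ge8C_*$ so large that Lemma 3.5 applies. Then (3.5) yields
$$|\widehat x(\theta)|\le M-\frac{K^2}{8M\delta^2}+C_*+\frac{C_*K}{M\delta^2}\le M+C_*.\tag{5.4}$$

From here on all implied constants are absolute. By (3.1), (5.2) and (5.4),
$$|\widehat x(\theta)|\le\sqrt N+O(1),\qquad\theta\in\mathbb R.$$
In the other direction,
$$|\widehat x(\theta)|\ge M-O(1)-O\Big(\frac M{1+M^2\delta^2}\Big),\qquad\theta\in\mathbb R.$$
For $\delta\ge K/M$ this follows from (5.3) and the upper bound in (3.5). For $\delta<K/M$ it is trivial once the second implied constant is at least $1+K^2$.

Let $n$ be large, and take $L:=\lfloor n/16\rfloor$, so that $0\le n-N\le15$. Define
$$P_n(z):=\sum_{k=0}^Nx(k)z^k+\sum_{k=N+1}^nz^k.$$
Then $P_n\in\mathcal K_n$ and $|P_n(e(\theta))-\widehat x(-\theta)|\le15$. Since $M=\sqrt n+O(1)$ and $\delta(-\theta)=\delta(\theta)$, the two inequalities of the theorem follow. The finitely many remaining values of $n$ are covered by enlarging $C$. The last assertion of the theorem now follows from (1.1). $\square$

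**Proof of Corollary 2.2.** If $\delta\ge n^{-1/4}$, then $\sqrt n/(1+n\delta^2)\le1$, which gives the first assertion. The second follows from
$$\int_0^1\frac{\sqrt n}{1+n\,\delta(\theta)^2}\,d\theta\le16\pi.$$
Every $M_q(P_n)$ is at most $\sqrt n+C$. For $0<q\le1$, the inequality $y^q\ge1-|y-1|$, valid for $y\ge0$, and the second assertion give
$$\big(M_q(P_n)/\sqrt n\big)^q\ge1-O(n^{-1/2}).$$
Bernoulli's inequality then yields $M_q(P_n)\ge\sqrt n-O(1/q)$. For $q\ge1$ we use $M_q(P_n)\ge M_1(P_n)$. $\square$

**Proof of Corollary 2.3.** The polynomial $P_n$ shows that
$$\sqrt{n+1}\ge\mu(n)\ge\frac{n+1}{\sqrt n+C}\ge\sqrt n-C.\qquad\square$$
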